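\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Del}{\mathrm{Del}}
\newcommand{\Recover}{\textup{\texttt{Recover}}}
\newcommand{\Descend}{\textup{\texttt{Descend}}}
\newcommand{\Estimate}{\textup{\texttt{Estimate}}}

\title{Trace reconstruction in time $\exp\big((\log n)^{2+o(1)}\big)$,\\ and faster at low deletion rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{trace} of $x\in\{0,1\}^n$ is what remains after each bit is deleted independently with probability $\delta$. Trace reconstruction asks to recover an arbitrary $x$ from independent traces. Chen, De, Lee, Servedio and Sinha did this in polynomial time for $\delta\le n^{-(1/3+\eps)}$. The best bounds to date, from 2026 preprints of OpenAI, are $n^{\tilde O(1/\eps^2)}$ for $\delta=n^{-\eps}$ and $\exp((\log n)^{3+o(1)})$ for constant $\delta$.

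We reduce these bounds, for both traces and time, to $n^{O(1/\eps)}$ and $\exp((\log n)^{2+o(1)})$. At every deletion rate between $1/n$ and an inverse power of $\log n$, our bound is $n^{O(\log n/\log(1/\delta))}$. The algorithm estimates very coarse Fourier statistics of $x$ and decodes successively finer ones from them. It keeps several window widths available at each stage and lets the data choose among them.
\end{abstract}

\section{Introduction}

The \emph{deletion channel} with rate $\delta$ removes each bit of a string $x\in\{0,1\}^n$ independently with probability $\delta$, and outputs the other bits in order. We call the output a \emph{trace} and write $\Del_\delta(x)$ for its distribution. In worst-case \emph{trace reconstruction}, an algorithm knows $n$ and $\delta$, receives independent traces, and must output $x$ with high probability, whatever $x$ is.

For constant $\delta$ the known upper bounds long had the form $\exp(n^{\Theta(1)})$. The power of $n$ fell from $1/2$ \cite{HMPW} to $1/3$ \cite{DOS,NP} and then to $1/5$ \cite{Chase}, up to logarithmic factors. In 2026 Burudgunte, Valiant and Wang \cite{BVW} showed that quasipolynomially many traces suffice. Two preprints of OpenAI \cite{OAIa,OAIb} sharpened their bound to
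\begin{equation}\label{eq:old}
\exp\Big(O\Big(\frac{\log n}{1-\delta}\cdot \mathsf X^2(1+\log \mathsf X)^6\Big)\Big),
\qquad \mathsf X:=1+\frac{\log n}{1+\log(1/\delta)},
\end{equation}
and \cite{OAIa} gives an algorithm whose running time is polynomial in this quantity. In the other direction, $n^{\Omega(\log(\delta^3\log n))}$ traces are necessary whenever $\delta^3\log n\to\infty$ \cite{OAIc}.

\medskip
{\bf The low deletion rate regime.} Batu, Kannan, Khanna and McGregor \cite{BKKM} achieved polynomial time for $\delta\le n^{-(1/2+\eps)}$. Chen, De, Lee, Servedio and Sinha \cite{CDLSS} reached $\delta\le n^{-(1/3+\eps)}$ and raised the question of handling larger rates. The bound \eqref{eq:old} answers it for every $\delta=n^{-\eps}$, with a polynomial of degree $\tilde O(1/\eps^2)$. What remains is to determine how fast the cost grows as $\delta$ increases.

\subsection{This work: An exponent linear in $\log n/\log(1/\delta)$}

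We replace the factor $\mathsf X^2(1+\log\mathsf X)^6$ in \eqref{eq:old} by $\mathsf X$ at low deletion rates, and by $\mathsf X^{1+o(1)}$ at all other rates bounded away from $1$.

\begin{theorem}\label{thm:main}
Fix $c\in(0,1)$ and let $1/n\le\delta\le 1-c$. There is an algorithm \Recover\ that, for every $x\in\{0,1\}^n$, outputs $x$ with probability at least $9/10$ from independent samples of $\Del_\delta(x)$. Its number of traces and its running time are at most
\begin{enumerate}
\item[(a)] $n^{O(\log n/\log(1/\delta))}$, if $\delta\le(\log n)^{-c}$;
\item[(b)] $\exp\big((\log n)^2\cdot 2^{O(\sqrt{\log\log n})}\big)$, in all cases.
\end{enumerate}
The implied constants depend only on $c$.
\end{theorem}

In particular, rate $n^{-\eps}$ is handled in time $n^{O(1/\eps)}$, and every constant rate in time $\exp((\log n)^{2+o(1)})$. Rates below $1/n$ are trivial, because a trace then equals $x$ with probability at least $1/4$.

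The algorithm has two subroutines.
\begin{itemize}
\item \Estimate\ uses traces to approximate certain statistics of $x$ whose windows are as wide as the whole string.
\item \Descend\ uses no traces. It takes a known prefix of $x$ and accurate values of the statistics at one scale, and computes less accurate values of the statistics at roughly the square root of that scale.
\end{itemize}

{\bf Relation to earlier techniques.} The plan of repeatedly squaring the scale around the first unknown bit is due to \cite{BVW}. So is the use of Jensen's inequality at each scale. From \cite{OAIa,OAIb} we take Gaussian windows, products of at most four Fourier sums with small total frequency, and the propagation of phases along pairs of frequencies with prescribed differences. The contour deformation, the assignment of tree edges to gaps, and the one-parameter continuation in \Estimate\ have counterparts in \cite{OAIa}.

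The main new ingredient is the adaptive choice of window width in \Descend. With it, each scale multiplies the logarithm of the required accuracy by $4+o(1)$. The corresponding factors are $7.98$ in \cite{OAIa} and $8$ in \cite{OAIb}. We also give a slow initial schedule of scales that preserves this gain at constant $\delta$, and we decode by linear programming instead of a moment relaxation.

\section{Overview of our approach}

Suppose that $x_0,\dots,x_{d-1}$ are known and we want $x_d$. A statistic of level $0$ is the string itself. A statistic of level $j+1$ is a product of at most four windowed Fourier sums of level-$j$ statistics, at frequencies that nearly cancel. A statistic of window width $m$ varies slowly with the position of the window, so its own frequencies are at most about $1/m$. Its values well to the left of $d$ can be computed from the prefix.

\subsection{Overview of \Descend}

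Let $A(\theta)$ be the Fourier sum of a level-$j$ statistic $F$ in a wide window around $d$. We want $F(d)$ to accuracy about $\alpha$, given the level-$(j+1)$ products to accuracy about $\alpha^4$. Call $A(\theta)\overline{A(\theta-\omega)}$ a \emph{beat} at $\omega$. There are two favorable situations.

First, there may be a strong beat at every $\omega$ in the frequency band of $F$. Products of two neighboring beats then reveal all their phases, starting from $\omega=0$. Once the beats are known, products of three factors reveal $A(\theta)$.

Second, all beats may be weak at some $\omega^*$ that is \emph{much smaller} than the bandwidth of $F$. Then $\log|A|$ has a very negative average around every frequency. By Jensen's inequality, $F(d)$ can be predicted from the known past of $F$.

The difficult situation is the one in between, where the beats weaken at a frequency comparable to the bandwidth. We avoid it by keeping statistics of $N$ different widths at each level and pooling their beats. The strength of the worst frequency in a band is monotone in the band, so for some two consecutive widths it is nearly the same. There the two arguments can be combined with almost no loss. \Descend\ recovers the statistics of only one width, and one width is all that the next call needs.

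\subsection{Overview of \Estimate}

Unrolling a statistic gives a sum over placements of a tree on the integers, with a modulated Gaussian on each edge. Once the order of the vertices is fixed, this is a superposition of generating functions in the gaps between them. The channel acts on such generating functions in a simple way. An isolated edge of length $m$ and frequency $\theta$ is cheap to handle if $\delta m\theta^2\lesssim1$, which is why the scale can be squared. If $k$ edges overlap, their frequencies add, and the relevant quantity becomes $\delta m\min\{|\theta|,k\theta^2\}$.

\subsection{The overall algorithm}

Our trees have $k=\mathrm{polylog}(n)$ edges. We let the widths grow geometrically until they exceed a power of $k$, and from then on we nearly square them. There are about $\log_2\mathsf X$ squarings. Each costs a factor of about $4$ in the exponent, which starts at $O(\log(1/\delta))$ for small $\delta$. The final exponent is about $\mathsf X^2\log(1/\delta)\approx\mathsf X\log n$. The geometric phase has $O(1)$ levels in case (a) of Theorem~\ref{thm:main}, and $O(\sqrt{\log\log n})$ levels in case (b).

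\subsection{Discussion}

Theorem~\ref{thm:main} does not close the problem. At constant $\delta$, a gap remains between $n^{\Omega(\log\log n)}$ and $n^{(\log n)^{1+o(1)}}$. We also do not obtain polynomial time at any rate $\delta=n^{-o(1)}$, and unlike \eqref{eq:old} our result does not cover $\delta\to1$. \Descend\ treats statistics as arbitrary bounded sequences. We expect that further progress will have to exploit the fact that they come from a binary string.

\section{Preliminaries}

{\bf Notation.} Logarithms are natural and $p:=1-\delta$. We index $x$ from $0$ to $n-1$ and set $x_t=0$ for all other $t\in\Z$. Traces are extended in the same way. We assume that $n$ is large in terms of $c$; for bounded $n$ one can wait for a trace with no deletions. Running times count arithmetic operations, evaluations of elementary functions, and draws of uniform or Gaussian variables.

\medskip\noindent
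{\bf Windows.} For $m\ge1$ let $\phi_m(u):=e^{-u^2/m^2}/(3m)$. For every real $v$ we have $\sum_{u\in\Z}e^{-(u-v)^2/m^2}\le1+\sqrt\pi m\le3m$. Completing the square gives
\begin{equation}\label{eq:mgf}
\sum_{u\in\Z}\phi_m(u)e^{su}\le e^{s^2m^2/4}\qquad(s\in\mathbb R).
\end{equation}
For a bounded sequence $F:\Z\to\mathbb C$ and real $\theta$, define
\[
(T_{m,\theta}F)(t):=\sum_{u\in\Z}\phi_m(u)\,e^{-\ii\theta u}F(t+u).
\]
If $|F|\le1$, this has modulus at most $1$. It is then $m$-Lipschitz in $\theta$, since $\sum_u|u|\phi_m(u)\le m$.

\begin{definition}
The only \emph{statistic} of level $0$ is $X(t):=x_t$. A statistic of level $j+1$ and \emph{width} $m\ge3$ is a pointwise product
\[
F=\prod_{a=1}^qT_{m,\theta_a}F_a,\qquad 1\le q\le4,\qquad\Big|\sum_a\theta_a\Big|\le\frac1m,
\]
where the $F_a$ are statistics of level $j$, of width at most $m/2$ if $j\ge1$.
\end{definition}

Statistics are bounded by $1$. The conjugate of a statistic is again a statistic, obtained by negating all frequencies. We write $F^x$ when the string needs to be named.

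\medskip\noindent
{\bf Trees.} A level-$j$ statistic corresponds to a rooted tree of depth $j$, with at most four children per vertex. Each edge $e$ has a width $m_e$ and a frequency $\theta_e$, and
\begin{equation}\label{eq:tree}
F(t)=\sum_{(t_v)}\ \prod_e\phi_{m_e}(u_e)\,e^{-\ii\theta_eu_e}\prod_{v\text{ leaf}}x_{t_v}.
\end{equation}
The sum is over integer positions $t_v$ of the vertices, with the root at $t$. The number $u_e$ is the position of the child of $e$ minus that of its parent.

The following routine lemma is proved in Appendix~\ref{app:basic}. Throughout, $\lambda_*$ is a sufficiently large absolute constant.

\begin{lemma}\label{lem:basic}
Let $F$ be a statistic of level $j\ge1$ and width $m$, and let $\lambda\ge\max\{\lambda_*,2j\}$.
\begin{enumerate}
\item[(i)] If $M\ge m$ and $10\sqrt\lambda/m\le|\theta|\le\pi$, then $|T_{M,\theta}F(t)|\le e^{-3\lambda}$ for all $t$.
\item[(ii)] If $x$ and $x'$ agree before position $d$, and $t<d-3m\sqrt\lambda$, then $|F^x(t)-F^{x'}(t)|\le e^{-3\lambda}/2$.
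\end{enumerate}
\end{lemma}

\section{The main algorithm}\label{sec:main}

\subsection{The two subroutines}

Fix a position $d$, a width $M\ge3$, a real $\lambda\ge\lambda_*$ and an integer $N\ge4$. Write
\[
\alpha:=e^{-\lambda},\qquad A_F(\theta):=(T_{M,\theta}F)(d).
\]

\begin{definition}\label{def:ladder}
A \emph{ladder} consists of nonempty finite families $\calF_1,\dots,\calF_N$ of sequences bounded by $1$, together with numbers $\pi\ge\beta_1\ge\dots\ge\beta_{N+1}>0$ and $W_1,\dots,W_N\ge0$, such that for all $i\le N$ and $F\in\calF_i$:
\begin{enumerate}
\item[(L1)] $|A_F(\theta)|\le\alpha^3$ whenever $\beta_i<|\theta|\le\pi$;
\item[(L2)] for $t<d-W_i$, a value $F^\circ(t)$ with $|F^\circ(t)-F(t)|\le\alpha^3$ is available;
\item[(L3)] $\beta_{i+1}W_i\le\lambda/N^2$.
\end{enumerate}
\end{definition}

Put $\calF:=\bigcup_i\calF_i$, and define the grids
\[
\Theta:=\tfrac{\alpha^2}{M}\Z\cap[-\pi,\pi],\qquad \Omega:=\tfrac1M\Z\cap[0,\beta_1].
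\]

\begin{definition}\label{def:tests}
Let $F$ range over $\calF$ and $\theta$ over $\Theta\cap[-\beta_1,\beta_1]$. A \emph{beat} at $\omega\in\Omega$ is a product $A_F(\theta)\overline{A_F(\theta-\omega)}$. The \emph{tests} of width $M$ are the following products, where $Z$ and $Z'$ are arbitrary beats at $\omega$ and $\omega'$:
\begin{enumerate}
\item[(T1)] $|A_F(\theta)|^2$;
\item[(T2)] $Z\overline{Z'}$, when $|\omega-\omega'|\le1/M$;
\item[(T3)] $A_F(\theta)\overline Z$ when $|\theta-\omega|\le1/M$, and $A_F(\theta)Z$ when $|\theta+\omega|\le1/M$.
\end{enumerate}
\end{definition}

A test involves at most two members of $\calF$, so there are at most $|\calF|^2(M/\alpha)^{O(1)}$ tests. Suppose that $\calF$ consists of level-$j$ statistics, of width at most $M/2$ if $j\ge1$. Then each test is the value at $d$ of a level-$(j+1)$ statistic of width $M$, whose new frequencies have absolute value at most $2\beta_1$. We identify the test with that statistic.

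\begin{theorem}\label{thm:descend}
Suppose that \Descend\ is given the parameters of a ladder, the values in \textup{(L2)}, and every test of width $M$ to within $\alpha^4/(100M)$. Then it returns an index $i\le N$ and, for every $F\in\calF_i$, the value $F(d)$ to within
\[
400M\alpha^{1-3/N}.
\]
It is deterministic and runs in time polynomial in $|\calF|$, $N$, $M$ and $1/\alpha$.
\end{theorem}

\begin{theorem}\label{thm:estimate}
Let $\delta\le1-c$ and $b\ge1$. Let $F$ be a statistic of width at least $n$ whose tree has at most $k$ edges, each satisfying
\begin{equation}\label{eq:edge}
\delta m_e\min\{|\theta_e|,k\theta_e^2\}\le b.
\end{equation}
Put $B:=k^k\exp(kb^2)\prod_em_e$. Given $0\le d<n$ and $\eps,\zeta\in(0,1/2)$, \Estimate\ returns $F(d)$ to within $\eps$ with probability at least $1-\zeta$. It uses $(B/\eps)^{O(1)}\log(1/\zeta)$ traces and time, where the implied constant depends only on $c$.
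\end{theorem}

\subsection{The \Recover\ algorithm}

{\bf Scales.} Let
\[
\ell:=\log\log n,\qquad h:=\max\{\log(1/\delta),\,100\sqrt\ell\},\qquad j_0:=\lceil100\ell/h\rceil,\qquad L:=j_0h/2,
\]
and write $j_+:=\max\{0,j-j_0\}$. The largest width at level $j$ is $R_j$, where
\[
\log R_j:=\begin{cases}jh/2&\text{if }j\le j_0,\\ \frac L2\big(2^{j_+}+(3/2)^{j_+}\big)&\text{if }j\ge j_0.\end{cases}
\]
Let $J$ be the least integer $J\ge j_0$ with $2^{J-j_0-1}L\ge\log n$. Then $R_J\ge n$. Put $k:=4^{J+1}$, which bounds the number of edges of a level-$J$ tree.

\medskip\noindent
{\bf Accuracies.} Let
\[
N_j:=(j_++3)^2,\qquad\lambda_0:=100h,\qquad\lambda_j:=\frac{4\lambda_{j-1}}{1-4/N_j},\qquad
\eps_0:=\frac13,\qquad\eps_j:=\frac{e^{-4\lambda_{j-1}}}{100R_j}.
\]

\noindent
{\bf Ladders.} At level $0$ take $\calF_{0,i}:=\{X\}$, $\beta_{0,i}:=\pi$ and $W_{0,i}:=0$ for all $i$. For $j\ge1$ and $1\le i\le N_j+1$ put
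\[
m_{j,i}:=R_j\,(30N_j^2)^{\,i-N_j},\qquad\beta_{j,i}:=10\sqrt{\lambda_j}/m_{j,i},\qquad W_{j,i}:=3\sqrt{\lambda_j}\,m_{j,i}.
\]
For $i\le N_j$, let $\calF_{j,i}$ be the set of tests of width $m_{j,i}$ formed from the level-$(j-1)$ families, with parameters $\lambda_{j-1}$ and $\beta_{j-1,1}$. As lists of trees, these families depend on neither $x$ nor $d$.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
{\bf Algorithm \Recover}
\begin{enumerate}
\item For every $0\le d<n$ and $F\in\calF_{J,N_J}$, run \Estimate\ on $F(d)$ with accuracy $\eps_J$ and failure probability $1/(10n|\calF_{J,N_J}|)$.
\item For $d=0,\dots,n-1$:
\begin{enumerate}
\item Set $i:=N_J$.
\item For $j=J-1,\dots,0$, run \Descend\ on the level-$j$ ladder, with $(\lambda,N,M)=(\lambda_j,N_j,m_{j+1,i})$ and the current estimates for $\calF_{j+1,i}$. Obtain $F^\circ$ by evaluating $F$ on the recovered prefix followed by zeros. Replace $i$ and the estimates by the output.
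\item Round the estimate of $X(d)$ to the nearer of $0$ and $1$, and output it as bit $d$.
\end{enumerate}
\end{enumerate}
\end{minipage}}
\end{center}

\subsection{Correctness of \Recover}

\begin{lemma}\label{lem:params}
The parameters satisfy the following.
\begin{enumerate}
\item[(i)] $4^J=O(4^{j_0}(\log n/h)^2)$, $k\le e^{3\ell}$, and $100h\,4^j\le\lambda_j=O(2^{j_0}4^jh)$.
\item[(ii)] For $j\ge1$ we have $m_{j,1}\ge1/\beta_{j,1}\ge3R_{j-1}$.
\item[(iii)] For $j\ge0$ we have $\lambda_j/N_j\ge\log(40000R_{j+1}^2)$.
\item[(iv)] Every edge of every statistic in $\calF_{J,N_J}$ satisfies \eqref{eq:edge} with $b:=\delta e^h\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $h\le\log n$, $j_0\le\sqrt\ell+1\le h/100+1$ and $L\ge\max\{50\ell,h/2\}$. Minimality of $J$ gives $2^{J-j_0}\le8\log n/h$. Hence $J+1\le2\ell$ and $k\le e^{3\ell}\le e^{L/16}$. The bounds on $\lambda_j$ hold because $(1-4/9)^{-1}\le2$ and $\sum_{j>j_0}1/N_j=O(1)$. This proves (i).

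Let $Q_j:=2\beta_{j,1}R_j$. By (i), and since $h$ is large,
\begin{equation}\label{eq:Q}
\log Q_j\le\tfrac12j_0\log8+O(\log h)+O((j_++1)^3)\le\tfrac h{50}(3/2)^{j_+}.
\end{equation}
Also $\log(R_j/R_{j-1})\ge\frac h8\,2^{j_+}$ for all $j\ge1$. Together these give (ii).

For (iii), note that $\log R_{j+1}\le(j+1)2^jh$. So the right side of (iii) is at most $3(j+1)2^jh$. This is at most $100h\,4^j/(j+3)^2\le\lambda_j/N_j$.

For (iv), an edge between levels $j+1$ and $j$ has $m_e\le R_{j+1}$ and $|\theta_e|\le Q_j/R_j$. If $j<j_0$, then $\delta m_e|\theta_e|\le\delta e^{h/2}Q_j\le\delta e^h$. If $j\ge j_0$, then $\log(R_j^2/R_{j+1})=\frac L4(3/2)^{j_+}$, while \eqref{eq:Q} gives $\log(kQ_j^2)\le(\frac1{16}+\frac2{25})L(3/2)^{j_+}$. Hence $\delta m_ek\theta_e^2\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
With probability at least $9/10$, all calls to \Estimate\ succeed. Assume this, and assume that the bits before $d$ have been recovered correctly. We prove the following by downward induction on $j$.
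\begin{quote}
{\bf Invariant:} \emph{At level $j$, the algorithm holds an index $i$ and the values $F(d)$ for all $F\in\calF_{j,i}$, each to within $\eps_j$.}
\end{quote}
Step 1 gives the invariant for $j=J$. Suppose that it holds at level $j+1$. The level-$j$ families form a ladder. For $j=0$ this is immediate. For $j\ge1$, (L1) and (L2) follow from Lemmas~\ref{lem:basic} and \ref{lem:params}(ii), provided $F^\circ$ is evaluated to within $e^{-3\lambda_j}/2$, and (L3) holds with equality.

Since $M\le R_{j+1}$, the accuracy $\eps_{j+1}$ is enough for Theorem~\ref{thm:descend}. By Lemma~\ref{lem:params}(iii), the output error is at most
\[
400R_{j+1}\,e^{-\lambda_j/N_j}\,e^{-\lambda_j(1-4/N_j)}\le\frac{e^{-\lambda_j(1-4/N_j)}}{100R_{j+1}}\le\eps_j.
\]
This proves the invariant. At level $0$ it determines $x_d$.

It remains to bound the cost. Let $s_j:=\sum_i|\calF_{j,i}|$. The count of tests and Lemma~\ref{lem:params}(iii) give $\log s_{j+1}\le2\log s_j+O(\lambda_j)$. Since $\lambda_{j+1}\ge4\lambda_j$, it follows that $\log s_j=O(\lambda_j)$. A value $F^\circ(t)$ can be computed up the tree, truncating the Gaussians, in time polynomial in $4^j$, $R_j$ and $\lambda_j$. So Step 2 takes time $n\exp(O(\lambda_J))$.

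In Step 1, each tree has at most $4^{J-j+1}$ edges between levels $j$ and $j-1$. Thus $\sum_e\log m_e\le\sum_j4^{J-j+1}\log R_j=O(4^Jh)$, and $\log B=O(4^J(\ell+b^2+h))$. By Theorem~\ref{thm:estimate} and Lemma~\ref{lem:params}, the logarithm of the total cost is
\[
O\Big(8^{j_0}\Big(\frac{\log n}h\Big)^2\big(h+\ell+b^2\big)\Big).
\]
If $\delta\le(\log n)^{-c}$, then $h=\log(1/\delta)\ge c\ell$, $b=1$ and $j_0=O(1)$. This gives (a). In general $j_0\le\sqrt\ell+1$ and $b\le e^{100\sqrt\ell}$, which gives (b).
\end{proof}

The next two sections prove Theorems~\ref{thm:descend} and \ref{thm:estimate}.

\section{Descending one level: Proof of Theorem~\ref{thm:descend}}

Write $\eps:=\alpha^4/(100M)$ for the accuracy of the tests, so that $\sqrt\eps\le\alpha^2/10$. An estimate of a squared modulus to within $\eps$ gives the modulus to within $\sqrt\eps$.

\subsection{Choosing the width}

The tests (T2) with $Z=Z'$ give the modulus of every beat to within $\sqrt\eps$. For $\omega\in\Omega$, let $Z_\omega$ be a beat at $\omega$ with the largest estimated modulus. Let $z(\omega)$ be that estimate, capped at $1$. Define
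\[
a_i:=\max\Big\{\alpha^2,\ \min_{\omega\in\Omega,\ \omega\le\beta_i}z(\omega)\Big\}\qquad(1\le i\le N+1).
\]
Then $\alpha^2\le a_1\le\dots\le a_{N+1}\le1$. So there is an $i\le N$ with
\begin{equation}\label{eq:plateau}
a_{i+1}\le\alpha^{-2/N}a_i.
\end{equation}
This is the index that \Descend\ returns. Choose $\omega^*\in\Omega$ with $\omega^*\le\beta_{i+1}$ and $z(\omega^*)\le a_{i+1}$.

For the rest of the section fix $F\in\calF_i$. Write $A:=A_F$, $a:=a_i$, $W:=W_i$, and
\[
\err(\theta):=\frac{\alpha}{\sqrt a}\big(|A(\theta)|+a\big).
\]
This function is $2\pi$-periodic and $M$-Lipschitz, and $\alpha^2\le\err(\theta)\le2$.

\begin{lemma}\label{lem:pair}
For every real $\theta$ we have $\err(\theta)\,\err(\theta-\omega^*)\le7\alpha^{2-2/N}$.
\end{lemma}

\begin{proof}
Consider $|A(\theta)A(\theta-\omega^*)|$ for $\theta\in\Theta$. If $|\theta|\le\beta_1$, it is the modulus of a beat at $\omega^*$, so it is at most $a_{i+1}+\sqrt\eps$. Otherwise it is at most $\alpha^3$ by (L1). The product is $2M$-Lipschitz, and every real $\theta$ is within $\alpha^2/M$ of $\Theta$ modulo $2\pi$. So the product is at most $4a_{i+1}$ everywhere. Therefore
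\[
\err(\theta)\,\err(\theta-\omega^*)\le\frac{\alpha^2}a\big(4a_{i+1}+2a+a^2\big)\le7\alpha^2\,\frac{a_{i+1}}a,
\]
and \eqref{eq:plateau} finishes the proof.
\end{proof}

\subsection{Reading the Fourier sums}

\begin{lemma}\label{lem:read}
For each $\theta\in\Theta$ we can compute numbers $\tilde A(\theta)$ and $\rho(\theta)$ with
\[
|\tilde A(\theta)-A(\theta)|\le\err(\theta)\le\rho(\theta)\le3\,\err(\theta).
\]
\end{lemma}

\begin{proof}
By (T1) or (L1) we know $|A(\theta)|$ to within $a/2$. Adding $2a$ to this estimate and multiplying by $\alpha/\sqrt a$ gives $\rho(\theta)$.

If $a=\alpha^2$, then $\err(\theta)\ge|A(\theta)|$. If $|\theta|>\beta_i$, then $|A(\theta)|\le\alpha^3$. In both cases we take $\tilde A(\theta)=0$.

Otherwise $|\theta|\le\beta_i$, and every $\omega\in\Omega$ with $\omega\le\beta_i$ has $z(\omega)\ge a$, and hence $|Z_\omega|\ge a/2$. In this range the tests (T2) give $|Z_\omega|^2$ and $Z_\omega\overline{Z_{\omega-1/M}}$ with relative error at most
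\[
\tau:=\frac{4\eps}{a^2}\le\frac1{25M}.
\]
So they give each difference $\arg Z_\omega-\arg Z_{\omega-1/M}$ to within $2\tau$, modulo $2\pi$. The beat $Z_0$ is a positive real. Adding at most $\pi M$ differences gives $\arg Z_\omega$ to within $7M\tau$. Combining this with the modulus, we obtain $\tilde Z_\omega$ with
\[
|\tilde Z_\omega/Z_\omega-1|\le8M\tau\le1/2.
\]
Now take $\omega=\lfloor M|\theta|\rfloor/M$. If $\theta\ge0$, let $\tilde A(\theta)$ be the estimate of the test $A(\theta)\overline{Z_\omega}$ divided by the conjugate of $\tilde Z_\omega$. If $\theta<0$, let it be the estimate of $A(\theta)Z_\omega$ divided by $\tilde Z_\omega$. Since $|\tilde Z_\omega|\ge a/4$,
\[
|\tilde A(\theta)-A(\theta)|\le16M\tau|A(\theta)|+\frac{4\eps}a\le\frac{\alpha^4}{a^2}\big(|A(\theta)|+a\big)\le\err(\theta).
\]
The last step uses $\alpha/\sqrt a\le1$.
\end{proof}

\subsection{Predicting the value at $d$}

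Let $U:=2M\sqrt\lambda$. By \eqref{eq:mgf}, $\sum_{|u|>U}\phi_M(u)\le2\alpha^4\le\alpha^3$. \Descend\ finds a sequence $G$, supported on $|t-d|\le U$, such that
\begin{equation}\label{eq:lp}
\begin{aligned}
|G(t)|&\le2&&\text{for all }t,\\
|G(t)-F^\circ(t)|&\le\alpha^2&&\text{for }d-U\le t<d-W,\\
|A_G(\theta)-\tilde A(\theta)|&\le2\rho(\theta)&&\text{for }\theta\in\Theta.
\end{aligned}
\end{equation}
It outputs $G(d)$.

The restriction of $F$ to $|t-d|\le U$ satisfies these constraints even with every radius multiplied by $0.6$. We may therefore replace each disc by its inscribed square, and round the data to $O(\lambda+\log M)$ bits. This yields a feasible linear program of size $(M/\alpha)^{O(1)}$, whose solutions satisfy \eqref{eq:lp} if the squares are first shrunk slightly. The running time is as claimed, and the next lemma completes the proof of Theorem~\ref{thm:descend}.

\begin{lemma}
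Every solution of \eqref{eq:lp} satisfies $|G(d)-F(d)|\le400M\alpha^{1-3/N}$.
\end{lemma}

\begin{proof}
Consider the polynomial
\[
P(z):=\sum_{u\ge-W,\ |u|\le U}\phi_M(u)\,\big(F(d+u)-G(d+u)\big)\,z^{u+\lfloor W\rfloor}.
\]
The terms of $A(\theta)-A_G(\theta)$ that are omitted here contribute at most $\alpha^2+2\alpha^3\le2\alpha^2$. So for $\theta\in\Theta$, Lemma~\ref{lem:read} gives
\[
|P(e^{-\ii\theta})|\le\err(\theta)+2\rho(\theta)+2\alpha^2\le9\,\err(\theta).
\]
The left side is $3M$-Lipschitz in $\theta$. Passing to the nearest grid point, we get for all real $\theta$ that
\begin{equation}\label{eq:boundary}
|P(e^{-\ii\theta})|\le9(\err(\theta)+\alpha^2)+3\alpha^2\le21\,\err(\theta).
\end{equation}

Let $g(\theta):=\log(2/\err(\theta))\ge0$. By Lemma~\ref{lem:pair},
\begin{equation}\label{eq:g}
g(\theta)+g(\theta-\omega^*)\ge2\lambda(1-1/N)-1.
\end{equation}
Put $\sigma:=N\beta_{i+1}$. For an arbitrary real $\eta$, let
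\[
K(\theta):=\frac{\sigma}{\pi(\sigma^2+(\theta-\eta)^2)}
\]
be the Cauchy density centered at $\eta$. Since $|(\log K)'|\le1/\sigma$ and $\omega^*\le\sigma/N$, we have $K(\theta+\omega^*)\le e^{1/N}K(\theta)$. Integrating \eqref{eq:g} against $K$ therefore gives
\[
\int_{\mathbb R} gK\ \ge\ \frac{2\lambda(1-1/N)-1}{1+e^{1/N}}\ \ge\ \lambda(1-2/N)-1.
\]
The $2\pi$-periodization of $K$ is the Poisson kernel of the unit disc at radius $e^{-\sigma}$, and $\log|P|$ is subharmonic. Hence, by \eqref{eq:boundary},
\[
\log|P(e^{-\sigma-\ii\eta})|\le\int_{\mathbb R}\log|P(e^{-\ii\theta})|\,K(\theta)\,d\theta\le\log42+1-\lambda(1-2/N).
\]
This holds for every $\eta$, so it bounds $P$ on the whole circle $|z|=e^{-\sigma}$. The coefficient of $z^{\lfloor W\rfloor}$ in $P$ is $(F(d)-G(d))/(3M)$, and $\sigma W\le\lambda/N$ by (L3). Cauchy's estimate now gives
\[
|F(d)-G(d)|\le3M\cdot e^{\sigma W}\cdot42e\cdot\alpha^{1-2/N}\le400M\alpha^{1-3/N}.\qedhere
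\]
\end{proof}

\section{Estimating a statistic from traces: Proof of Theorem~\ref{thm:estimate}}

In this section, implied constants and the constant $C$ depend only on $c$.

\subsection{Gap generating functions}

In the expansion \eqref{eq:tree} of $F(d)$, move the root from $d$ to $-1$. The weight of edge $e$ becomes
\begin{equation}\label{eq:weight}
\phi_{m_e}(u_e-o_e)\,e^{-\ii\theta_e(u_e-o_e)},
\end{equation}
where $o_e=d+1$ for edges at the root and $o_e=0$ for the others. Since $F$ has width at least $n$, we have $0\le o_e\le m_e$.

Group the placements by the \emph{ordering} of the vertices, ties included. There are at most $(k+1)^{k+1}$ orderings. Fix one, with distinct positions $t_0<\dots<t_r$, where $r\le k$. The root is at $-1$, so a placement is determined by the gaps $g_l:=t_l-t_{l-1}\ge1$. We write $e\ni l$ if gap $l$ lies between the endpoints of $e$. Then $u_e=\varsigma_e\sum_{l:\,e\ni l}g_l$, with a sign $\varsigma_e$ fixed by the ordering.

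Let $\Lambda$ be the set of indices $l$ for which $t_l$ holds a leaf. For $|z_l|<1$ define
\[
S^x(z):=\sum_{g_1,\dots,g_r\ge1}\ \prod_{l=1}^rz_l^{g_l-1}\prod_{l\in\Lambda}x_{t_l}.
\]
We use a standard identity (cf.\ \cite{Smoothed,Chase}). If $z_l=\delta+pw_l$ with $|w_l|<1$ for all $l$, then
\begin{equation}\label{eq:channel}
S^x(z)=p^{-r}\,\E_{y\sim\Del_\delta(x)}\big[S^y(w)\big].
\end{equation}
To see it, apply the channel to every position of the zero-extended string except $-1$, and keep that position fixed. The result is the zero-extended trace. A given tuple survives with probability $p^r$. Each of the $g_l-1$ positions inside gap $l$ independently contributes a factor of mean $\delta+pw_l$.

The value $S^y(w)$ can be computed in time $\mathrm{poly}(n,k)$. It is zero if a leaf is at or to the left of the root. Otherwise, the gaps to the left of the root or to the right of the last leaf give geometric series. The remaining sum is over positions in $[-1,n)$ and is evaluated by dynamic programming.

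\subsection{Expanding the Gaussians}

For each edge put
\[
\kappa_e:=\frac1{m_e}+\frac{24\,\delta}{c^2}\min\{|\theta_e|,k\theta_e^2\}.
\]
By \eqref{eq:edge}, $m_e\kappa_e=O(b)$. Let $\xi_e$ be independent centered Gaussians of variance $8/m_e^2$, and let
\[
s_e:=\kappa_e+\tfrac12|\xi_e|+\ii\xi_e,\qquad z_l:=\exp\Big(-\sum_{e\ni l}(s_e+\ii\varsigma_e\theta_e)\Big).
\]
Write $z_l=e^{-\sigma_l+\ii\psi_l}$, where $\sigma_l=\sum_{e\ni l}(\kappa_e+|\xi_e|/2)$. The tree is connected, so every gap is crossed by an edge and $\sigma_l>0$.

\begin{lemma}\label{lem:contour}
The contribution of the fixed ordering to $F(d)$ equals $\E_\xi[\chi(\xi)S^x(z)]$. Here $\chi$ is an explicit function that does not depend on $x$, and $|\chi|\le\exp(O(kb^2))$.
\end{lemma}

\begin{proof}
Fix an edge and drop its subscript. For real $v$,
\[
e^{-v^2/m^2}=\frac m{2\ii\sqrt\pi}\int e^{m^2s^2/4-sv}\,ds.
\]
Along the imaginary axis this is the Fourier transform of a Gaussian. We move the contour to $s=\kappa+|\xi|/2+\ii\xi$, $\xi\in\mathbb R$. This is allowed because $\mathrm{Re}(s^2)\le2\kappa^2-(\mathrm{Im}\,s)^2/2$ on and between the two contours.

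Take $v=|u|-\varsigma o$, so that $v^2=(u-o)^2$. The weight \eqref{eq:weight} becomes an integral of $e^{-(s+\ii\varsigma\theta)|u|}$ against a complex density in $\xi$. The modulus of this density is at most
\[
\exp\Big(\frac{m^2\kappa^2}2+m\kappa-\frac{m^2\xi^2}8+\frac{m|\xi|}2\Big)\le e^{O(b^2)}\,e^{-m^2\xi^2/16}.
\]
This is at most $e^{O(b^2)}$ times the density of $\xi_e$.

Now multiply over the edges, and use $\prod_ee^{-(s_e+\ii\varsigma_e\theta_e)|u_e|}=\prod_lz_l^{g_l}$. The sum over the gaps converges absolutely, uniformly in $\xi$, so it can be moved inside the expectation. We absorb the extra factor $\prod_lz_l$ into $\chi$.
\end{proof}

Put $\sigma_*:=c^2/48$. Call gap $l$ \emph{slow} if $\sigma_l\le\sigma_*$, and \emph{fast} otherwise.

\begin{lemma}\label{lem:gaps}
The following hold for every $\xi$.
\begin{enumerate}
\item[(i)] There are distinct edges $e(1),\dots,e(r)$ with $\sigma_l\ge1/m_{e(l)}$.
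\item[(ii)] If gap $l$ is slow, then $w_l:=(z_l-\delta)/p$ satisfies $|w_l|\le1-\sigma_l/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The displacements along the edges of a tree determine all positions relative to the root. So the linear map $g\mapsto(\sum_{l:\,e\ni l}g_l)_e$ is injective on $\mathbb R^r$, and its matrix has a nonzero $r\times r$ minor. A nonzero term in the expansion of that minor assigns to the gaps distinct edges $e(l)\ni l$. Then $\sigma_l\ge\kappa_{e(l)}\ge1/m_{e(l)}$.

(ii) Drop the subscript $l$. Among the edges crossing the gap, let $E_1$ contain those with $|\theta_e|\le k\theta_e^2$, and let $E_2$ contain the rest. Since $\sum_{e\ni l}|\xi_e|\le2\sigma$,
\[
|1-e^{\ii\psi}|\le2\sigma+\min\Big\{2,\sum_{E_1}|\theta_e|\Big\}+\sum_{E_2}|\theta_e|.
\]
By Cauchy--Schwarz, the definition of $\kappa_e$, and $\sigma\le\sigma_*$,
\[
\delta|1-e^{\ii\psi}|^2\le12\sigma^2+6\delta\sum_{E_1}|\theta_e|+3\delta k\sum_{E_2}\theta_e^2\le12\sigma^2+\frac{c^2\sigma}4\le\frac{c^2\sigma}2.
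\]
Now $|z-\delta|^2=(e^{-\sigma}-\delta)^2+\delta e^{-\sigma}|1-e^{\ii\psi}|^2$, and $0\le e^{-\sigma}-\delta\le pe^{-\sigma}$. Since $p\ge c$, we get $|w|^2\le e^{-2\sigma}+\sigma/2\le1-\sigma/2$.
\end{proof}

\subsection{Analytic continuation in the fast gaps}

The parameter of a fast gap may lie outside the disc in which \eqref{eq:channel} applies. We reach all such parameters with a single continuation, using a change of variable as in Barvinok's interpolation method \cite{Barvinok}. Let $H:=C^k\prod_em_e$, with $C$ sufficiently large.

\begin{lemma}\label{lem:continue}
Given the ordering, $\xi$ and $\eps'\in(0,1/2)$, we can compute from one trace a random variable of modulus at most $(H/\eps')^{O(1)}$ whose mean is within $\eps'$ of $S^x(z)$. The time required is $\mathrm{poly}(n,k,\log(H/\eps'))$.
\end{lemma}

\begin{proof}
For complex $\nu$, let $z_l(\nu):=\delta+\nu(z_l-\delta)$ on the fast gaps and $z_l(\nu):=z_l$ on the slow gaps. Put $f(\nu):=S^x(z(\nu))$. We want $f(1)$.

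Let $\mathcal N$ be the set of points at distance less than $\sigma_*/8$ from $[0,1]$. A fast gap has $|z_l(\nu)|\le\max\{\delta,e^{-\sigma_*}\}\le1-\sigma_*/2$ for $\nu\in[0,1]$. Hence it has $|z_l(\nu)|\le1-\sigma_*/4$ on $\mathcal N$. So $f$ is analytic on $\mathcal N$, and by Lemma~\ref{lem:gaps}(i),
\[
|f(\nu)|\le\prod_l\frac1{1-|z_l(\nu)|}\le H\qquad(\nu\in\mathcal N).
\]
If $|\nu|\le c/4$, every fast gap has $|z_l(\nu)-\delta|/p\le1/2$. For such $\nu$, Lemma~\ref{lem:gaps} and \eqref{eq:channel} give an unbiased estimator of $f(\nu)$ from one trace, of modulus at most $H$.

For a constant $\gamma\in(0,1)$, let
\[
\Phi(v):=\frac{\log(1-\gamma v)}{\log(1-\gamma)},\qquad\varrho:=\frac{1+1/\gamma}2>1.
\]
Then $\Phi(0)=0$ and $\Phi(1)=1$. For $|v|\le\varrho$, the number $1-\gamma v$ has positive real part, and its modulus lies between $(1-\gamma)/2$ and $2$. So $\Phi(v)$ is within $3/|\log(1-\gamma)|$ of $[0,1]$. Choose $\gamma$ so close to $1$ that $\Phi$ maps this disc into $\mathcal N$. Then choose a constant $\varrho_0\in(0,1)$ such that $|\Phi(v)|\le c/4$ for $|v|=\varrho_0$.

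The $q$th Taylor coefficient of $f\circ\Phi$ at $0$ has modulus at most $H\varrho^{-q}$. So for some $D=O(\log(H/\eps'))$, the coefficients of index at most $D$ sum to within $\eps'$ of $f(1)$. By Cauchy's formula, that sum equals
\[
\E_v\Big[f(\Phi(v))\sum_{q=0}^Dv^{-q}\Big],
\]
where $v$ is uniform on the circle $|v|=\varrho_0$. Draw $v$, and replace $f(\Phi(v))$ by its unbiased estimator. The result has modulus at most $H(D+1)\varrho_0^{-D}=(H/\eps')^{O(1)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:estimate}}

Let $V:=(k+1)^{k+1}\exp(Ckb^2)$. This bounds the number of orderings times the supremum of $|\chi|$. Both $V$ and $H$ are $B^{O(1)}$.

In one round, \Estimate\ goes through all the orderings. For each, it draws $\xi$ and a trace, applies Lemma~\ref{lem:continue} with $\eps'=\eps/(2V)$, and multiplies the result by $\chi(\xi)$. It then adds these numbers. By Lemma~\ref{lem:contour}, the sum has mean within $\eps/2$ of $F(d)$, and its modulus is at most $(B/\eps)^{O(1)}$.

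By Hoeffding's inequality, applied to the real and imaginary parts, the average of $(B/\eps)^{O(1)}\log(1/\zeta)$ independent rounds is within $\eps$ of $F(d)$ with probability at least $1-\zeta$. Since $B\ge n$, the running time obeys the same bound.\qed

\appendix

\section{Bandwidth and locality of statistics}\label{app:basic}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
(i) Write $F=\prod_{a=1}^qT_{m,\theta_a}F_a$ and $\eta:=\sum_a\theta_a$. Since $|F_a|\le1$,
\[
|T_{M,\theta}F(t)|\le\sum_{t_1,\dots,t_q}\Big|\sum_{\tau\in\Z}e^{\ii(\eta-\theta)\tau}\,\phi_M(\tau-t)\prod_a\phi_m(t_a-\tau)\Big|.
\]
As a function of $\tau$, the product of windows is a positive multiple of $e^{-(\tau-v)^2/w^2}$ for some real $v$. Here $w^{-2}=qm^{-2}+M^{-2}\le5m^{-2}$, so $w\ge m/\sqrt5\ge1$. The distance from $\eta-\theta$ to $2\pi\Z$ is at least $|\theta|-1/m\ge9\sqrt\lambda/m$. By Poisson summation,
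\[
\Big|\sum_\tau e^{\ii(\eta-\theta)\tau}e^{-(\tau-v)^2/w^2}\Big|\le\sqrt\pi\,w\sum_{l\in\Z}e^{-w^2(\eta-\theta+2\pi l)^2/4}=O\big(we^{-81\lambda/20}\big).
\]
Without the oscillating factor, the same sum is at least $\sqrt\pi w-1\ge w/2$. The product of windows has total mass at most $1$ over $(\tau,t_1,\dots,t_q)$. Hence $|T_{M,\theta}F(t)|=O(e^{-81\lambda/20})\le e^{-3\lambda}$.

(ii) A term of \eqref{eq:tree} can differ between $x$ and $x'$ only if some leaf lies more than $W:=3m\sqrt\lambda$ to the right of the root. The widths at least halve along a path from the root, so their squares sum to at most $2m^2$. By \eqref{eq:mgf} with $s=W/m^2$, the placements in which a given leaf is that far to the right have total absolute weight at most
\[
e^{s^2m^2/2-sW}=e^{-9\lambda/2}.
\]
There are at most $4^j\le e^\lambda$ leaves, so the difference is at most $e^{-7\lambda/2}\le e^{-3\lambda}/2$.
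\end{proof}

\end{document}
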